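\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\def\bN{\mathbb{N}}
\def\bZ{\mathbb{Z}}
\def\bR{\mathbb{R}}
\def\bP{\mathbb{P}}
\def\bE{\mathbb{E}}
\def\al{\alpha}
\def\ga{\gamma}
\def\eps{\epsilon}
\def\om{\omega}
\def\Om{\Omega}
\def\ka{\kappa}

\title{Sharp growth estimates for random Grigorchuk groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the upper and lower growth exponents of every Grigorchuk group
$G_\om$, $\om\in\{0,1,2\}^{\bN}$. For any ergodic shift-invariant measure the
two exponents almost surely equal $\log 2/\chi$, where $\chi$ is the Lyapunov
exponent of a product of $3\times3$ matrices. For the uniform Bernoulli measure
this number lies between $0.818$ and $0.824$, and the fluctuations around it are
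Gaussian. When all three letters occur in $\om$ with bounded gaps, we find the
growth function up to equivalence. In particular, the growth of the first
Grigorchuk group is equivalent to $e^{r^{\al_0}}$, $\al_0=0.7674\ldots$
\end{abstract}

\maketitle

\section{Introduction}

The groups of intermediate growth constructed by Grigorchuk in \cite{Gri84} are
indexed by infinite sequences $\om$ in three letters. A probability measure on
sequences therefore defines a random group $G_\om$, and one can ask how fast this
group grows. Benli, Grigorchuk and Vorobets \cite{BGV14} considered ergodic
shift-invariant measures under which every letter occurs infinitely often. They
proved that the growth is almost surely at most $e^{r^\al}$ for some $\al<1$, and
that $\al=0.999$ works for the uniform Bernoulli measure. They asked how tightly
the growth of a random group can be enclosed between two functions.

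Upper bounds in this subject come from contraction of length. Bartholdi
\cite{Bar98} (see also Muchnik and Pak \cite{MP01}) bounded the growth of the
first Grigorchuk group $G_{(012)^\infty}$ by $e^{r^{\al_0}}$, where
$\al_0\approx0.7674$. Bartholdi and Erschler \cite{BE14} extended the method to
general sequences, expressed the bound through products of three matrices, and
showed that it is sharp for certain permutational wreath products over $G_\om$.

Lower bounds for the groups $G_\om$ themselves are harder. The strongest ones
for torsion groups are due to Erschler and Zheng \cite{EZ20}, who constructed
random walks with heavy tails and nontrivial Poisson boundary. They obtained the
bound $e^{r^{\al_0-\eps}}$, for every $\eps>0$, for the first Grigorchuk group,
and found the growth exponent for every periodic sequence containing all three
letters. Their work leaves two gaps. It assumes a condition $\mathrm{Fr}(D)$,
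which requires certain short words to recur in $\om$ with bounded gaps and fails
for almost every Bernoulli sequence. It also does not determine the growth
function up to equivalence. Whether $\eps$ can be removed for the first
Grigorchuk group is recorded as an open problem in \cite{Gri26}.

This paper closes both gaps. Several of the tools are borrowed. The use of germs
modulo a subgroup of order two to bound growth from below is due to Erschler
\cite{Ers04}. The substitutions we use come from \cite{BE12,BE14}. The elements
built from them, their cube independence, and the idea of forming random products
of them are taken from \cite{EZ20}. The upper bound is that of \cite{BE14}, and
we reprove it in the form we need. The new step is a finite coding argument that
replaces the Poisson boundary. We write a message into the germs of a long
product and show that most of it can be read back. Factors that damage the
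message are used rarely, and harmless factors from deeper levels of the tree
take their place. A second step, based on the Sauer--Shelah lemma, lets us change
the type of germ between scales, which removes all assumptions on $\om$.

\section{Statement of main results}\label{sec:results}

Let $\Om=\{0,1,2\}^{\bN}$ and let $\tau$ be the shift on $\Om$. We write $\Om_0$
for the set of eventually constant sequences and $\Om_\infty$ for the set of
sequences containing each letter infinitely often. A finite word is
\emph{complete} if it contains all three letters. The growth function of $G_\om$
with respect to its four standard generators is denoted by $\ga_\om$. As in
\cite{BGV14}, for $\om\in\Om_0$ the symbol $G_\om$ means the corresponding limit
group (see Section~\ref{sec:prelim}).

Up to the order of coordinates and transposition, the matrices of
\cite{BE14,EZ20} are
$$
M_0=\begin{pmatrix}1&0&0\\1&2&0\\1&0&2\end{pmatrix},\quad
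M_1=\begin{pmatrix}2&1&0\\0&1&0\\0&1&2\end{pmatrix},\quad
M_2=\begin{pmatrix}2&0&1\\0&2&1\\0&0&1\end{pmatrix}.
$$
Let $L_n=L_n(\om)$ be the sum of all entries of $M_{\om_1}\cdots M_{\om_n}$, so
that $L_0=3$. The top Lyapunov exponent of a $\tau$-invariant probability measure
$\mu$ is
$$\chi(\mu)=\lim_{n\to\infty}\frac1n\int\log L_n\,d\mu .$$
Finally, let $\lambda\approx2.4675$ be the positive root of $X^3-X^2-2X-4$, and
put $\al_0=\log2/\log\lambda$.

\begin{thm}\label{t:random}
Let $\mu$ be an ergodic $\tau$-invariant Borel probability measure on $\Om$.
\begin{itemize}
\item[a)] For $\mu$-almost every $\om$,
$$\lim_{r\to\infty}\frac{\log\log\ga_\om(r)}{\log r}=\al(\mu):=\frac{\log2}{\chi(\mu)}.$$
Moreover $\al_0\le\al(\mu)\le1$, and $\al(\mu)<1$ if and only if
$\mu(\Om_\infty)=1$.
\item[b)] For the uniform Bernoulli measure, $0.818<\al(\mu)<0.824$.
\end{itemize}
\end{thm}

The interval given in \cite{BGV14} for the Bernoulli measure is $[0.5,\,0.999]$.
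We deduce Theorem~\ref{t:random} from an estimate that holds uniformly over the
whole family.

\begin{thm}\label{t:all}
There is an absolute constant $C$ such that for every $\om\in\Om$ and $n\ge2$,
$$2^{\,n-Cn/\log n}\le\log\ga_\om(L_n)\le12(n+3)\,2^n .$$
Consequently, $\log\log\ga_\om(r)/\log r$ has the same upper and lower limits as
the sequence $n\log2/\log L_n$. The lower limit is always at least $\al_0$.
\end{thm}

The last statement raises the general lower bound $e^{\sqrt r}$ for this family
\cite[Theorem 4]{BGV14} to $e^{r^{\al_0-\eps}}$. It also shows that the threshold
$\theta_0=\al_0$ in the theorem on generic oscillation \cite[Theorem 3]{BGV14}
cannot be lowered.

When the letters are well distributed, only a constant factor is lost.

\begin{thm}\label{t:sharp}\mbox{}
\begin{itemize}
\item[a)] Suppose that all subwords of $\om$ of length $T$ are complete. There is
$C=C(T)$ such that for all $n$,
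\begin{equation}\label{e:sharp}
C^{-1}2^n\le\log\ga_\om(L_n)\le C\,2^n .
\end{equation}
\item[b)] If $\om$ is periodic with complete period $\om_1\ldots\om_q$, then
$\ga_\om(r)\sim e^{r^\al}$, where $\al=q\log2/\log\Lambda$ and $\Lambda$ is the
spectral radius of $M_{\om_1}\cdots M_{\om_q}$. In particular, the growth of the
first Grigorchuk group is equivalent to $e^{r^{\al_0}}$.
\item[c)] Let $\mu$ be as in Theorem~\ref{t:random}, with $\mu(\Om_\infty)=1$.
For every $\eps>0$ there is $C$ such that, for each $n$, the inequalities
\eqref{e:sharp} hold with probability at least $1-\eps$.
\end{itemize}
\end{thm}

For Bernoulli sequences no single function describes the growth, as our last
result shows.

\begin{thm}\label{t:clt}
Let $\mu$ be the uniform Bernoulli measure, let $\al=\al(\mu)$, and put
$$X_r(\om)=\frac{\log\log\ga_\om(r)-\al\log r}{\sqrt{\log r}} .$$
\begin{itemize}
\item[a)] Almost surely, $\log\log\ga_\om(L_n)=n\log2+O(\log n)$.
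\item[b)] As $r\to\infty$, $X_r$ converges in law to a centered Gaussian variable
of positive variance.
\item[c)] Almost surely, $\limsup X_r=+\infty$ and $\liminf X_r=-\infty$. For
$(\mu\times\mu)$-almost every $(\om,\om')$, neither $\ga_\om\preceq\ga_{\om'}$
nor $\ga_{\om'}\preceq\ga_\om$.
\end{itemize}
\end{thm}

In the terminology of \cite{BGV14}, part c) says that almost every $G_\om$ has
oscillating growth of type
$\bigl(\exp(r^\al e^{-A\sqrt{\log r}}),\,\exp(r^\al e^{A\sqrt{\log r}})\bigr)$
for every $A>0$. So oscillation is typical for measure as well as for category,
though with a much smaller amplitude.

\section{Preliminaries}\label{sec:prelim}

\subsection*{The groups and their growth functions}
Automorphisms act on the left on the binary tree $\{0,1\}^*$ and on its set of
rays $\{0,1\}^{\bN}$. The section $g_v$ is defined by $g(vw)=g(v)g_v(w)$, so that
$(gh)_v=g_{h(v)}h_v$. We write $(g_0,g_1)$ for the automorphism that fixes the
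first level and has sections $g_0,g_1$. The automorphism $a$ changes the first
digit and no other.

Let $V=\{1,x_0,x_1,x_2\}$ be the Klein four-group; the customary names of
$x_0,x_1,x_2$ are $d,c,b$. Let $\pi_i:V\to\bZ/2\bZ$ be the homomorphism with
kernel $\{1,x_i\}$. For $x\in V$ and $\om\in\Om\setminus\Om_0$ define recursively
$$x_\om=\bigl(a^{\pi_{\om_1}(x)},\,x_{\tau\om}\bigr).$$
The map $x\mapsto x_\om$ is an injective homomorphism, and we drop the subscript
$\om$ when it is clear. The group $G_\om$ is generated by $a,x_0,x_1,x_2$. We
write $|g|$ for word length and put $\ga_\om(r)=\#\{g\in G_\om:|g|\le r\}$.

The map $\om\mapsto G_\om$ extends to a continuous map from $\Om$ to the space of
marked groups \cite{Gri84}, \cite[Section 3]{BGV14}. This defines $G_\om$ for
$\om\in\Om_0$, and makes $\ga_\om(r)$ locally constant in $\om$ for each $r$.
\emph{In all lemmas and in Proposition~\ref{p:main}, statements about $G_\om$
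assume $\om\notin\Om_0$.}

As usual, $f\preceq g$ means that $f(r)\le g(Cr)$ for some $C$ and all $r\ge1$,
and $f\sim g$ means that $f\preceq g\preceq f$. By submultiplicativity, for every
positive integer $r$ and real $K\ge1$,
\begin{equation}\label{e:submult}
\log\ga_\om(Kr)\le\lceil K\rceil\log\ga_\om(r).
\end{equation}
The quantity we have to estimate is
$$\ka_n=\ka_n(\om)=2^{-n}\log\ga_\om(L_n).$$
Note that $\ka_0\ge1$ and $\ka_{n+1}\ge\ka_n/2$.

\subsection*{The numbers $L_n$}
Let $\ell_n(0),\ell_n(1),\ell_n(2)$ be the column sums of
$M_{\om_1}\cdots M_{\om_n}$. Put $l_n=\min_j\ell_n(j)$ and
$u_n(j)=L_n-2\ell_n(j)$. If $i=\om_n$ and $j\ne i$, then
\begin{equation}\label{e:rec}
\begin{gathered}
\ell_n(i)=L_{n-1},\qquad \ell_n(j)=2\ell_{n-1}(j),\qquad L_n=2L_{n-1}+u_{n-1}(i),\\
u_n(i)=u_{n-1}(i),\qquad u_n(j)=2u_{n-1}(j)+u_{n-1}(i).
\end{gathered}
\end{equation}
Since $u_0=(1,1,1)$, the three numbers $u_n(j)$ are positive. Their sum is $L_n$.

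\begin{lem}\label{l:L}\mbox{}
\begin{itemize}
\item[a)] $2L_{n-1}\le L_n\le3L_{n-1}$, $\;l_n\ge2l_{n-1}$, and $L_n\le(n+3)l_n$.
\item[b)] If $\om_{k+1}\ldots\om_n$ contains $T\ge1$ disjoint complete subwords,
then $l_n\ge L_k$ and $L_n\ge(7/6)^T2^{n-k}L_k$.
\item[c)] $L_n\le\lambda^{n+3}/4$. If $\om=(012)^\infty$, then also
$L_n\ge\lambda^{n+1}$.
\end{itemize}
\end{lem}

\begin{proof}
a) The first two claims follow from \eqref{e:rec} and $0<u_{n-1}(i)<L_{n-1}$. The
ratio $L_n/\ell_n(j)$ is at most $3$ if $n=0$ or $\om_n=j$. If $\om_n=i\ne j$, it
exceeds $L_{n-1}/\ell_{n-1}(j)$ by at most $1$, because
$u_{n-1}(i)\le L_{n-1}-u_{n-1}(j)=2\ell_{n-1}(j)$.

b) Each letter $j$ equals $\om_m$ for some $k<m\le n$, so
$\ell_n(j)\ge\ell_m(j)=L_{m-1}\ge L_k$. For the second claim it suffices, by a),
to treat $T=1$. Choose $j$ with $u_k(j)\ge L_k/3$ and the least $m>k$ with
$\om_m=j$. Then $u_{m-1}(j)\ge2^{m-1-k}L_k/3$, so $L_m\ge\frac76\,2^{m-k}L_k$.
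Now apply a).

c) For an ordering $(i,j,k)$ of the letters put
$F_n(i,j,k)=4u_n(i)+2\lambda u_n(j)+\lambda^2u_n(k)$. Since
$4+2\lambda+\lambda^2=\lambda^3$, we have $F_0=\lambda^3$, and \eqref{e:rec} gives
$$F_n(i,j,k)=\lambda F_{n-1}(j,k,i)\qquad\text{if }i=\om_n .$$
The smallest coordinate of $u_n$ is $u_n(\om_n)$, and $4<2\lambda<\lambda^2$. So
the maximum of $F_n$ is attained at an ordering that begins with $\om_n$. Hence
$4L_n\le\max F_n\le\lambda^{n+3}$. For $\om=(012)^\infty$, extended periodically
to all indices, we get
$\lambda^2L_n\ge F_n(\om_n,\om_{n-1},\om_{n-2})=\lambda^{n+3}$.
\end{proof}

The factor $7/6$ also appears in Bartholdi's exposition \cite{Bar15} of
\cite{BE14}.

\subsection*{Germs}
Let $o=111\ldots$ For $g\in G_\om$ and a ray $\xi$ there is a unique element
$x=\Phi(g,\xi)$ of $V$ such that $g_{\xi_1\ldots\xi_m}=x_{\tau^m\om}$ for all
large $m$. Indeed, for generators we have $\Phi(x,o)=x$ when $x\in V$, and all
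other values are trivial. The product rule for sections then gives existence in
general, together with the identity $\Phi(gh,\xi)=\Phi(g,h\xi)\Phi(h,\xi)$. For a
letter $i$ put
$$\phi_i=\pi_i\circ\Phi,\qquad Z_i(g)=\{\xi:\phi_i(g,\xi)=1\}.$$
Then, in $\bZ/2\bZ$,
\begin{equation}\label{e:cocycle}
\phi_i(gh,\xi)=\phi_i(g,h\xi)+\phi_i(h,\xi).
\end{equation}
In particular, $|Z_i(gh)|\le|Z_i(g)|+|Z_i(h)|$.

\begin{lem}\label{l:germs}\mbox{}
\begin{itemize}
\item[a)] $|Z_i(g)|\le\sum_{|v|=n}|g_v|$ for every $n$.
\item[b)] The union of the sets $Z_i(g)$ over $|g|\le r$ has at most $2r+1$
elements.
\item[c)] If $i\ne j$, the map $g\mapsto(Z_i(g),Z_j(g))$ is at most two-to-one.
\end{itemize}
\end{lem}

\begin{proof}
a) We have $|Z_i(g)|\le|g|$ by subadditivity, and $\Phi(g,v\xi)=\Phi(g_v,\xi)$.

b) By \eqref{e:cocycle}, the union lies in $\{ho:|h|\le r\}$. Every $V$-orbit of
rays has at most two points. So in the Schreier graph each ray has at most two
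neighbors other than itself.

c) Let $v$ be a vertex of level $m\ge1$ and let $v'$ be its sibling. Let
$\sigma(g,v)\in\bZ/2\bZ$ equal $1$ if $g_v$ changes the first digit, and $0$
otherwise. Then
$$\sigma(g,v)=\sum_\xi\phi_{\om_m}(g,v'\xi).$$
To see this, observe that both sides satisfy the identity
$c(gh,v)=c(g,hv)+c(h,v)$. Both vanish for $g=a$. For $g=x\in V$, both equal
$\pi_{\om_m}(x)$ at $v=1^{m-1}0$ and vanish elsewhere. Now the pair
$(Z_i(g),Z_j(g))$ determines $\Phi(g,\cdot)$, hence $\sigma(g,v)$ for every $v$
except the root. This leaves at most two possibilities for $g$.
\end{proof}

\subsection*{Results quoted without proof}
Besides elementary facts about Shannon entropy, Hoeffding's inequality and the
ergodic theorem, we use the following.

\begin{thm}\label{t:known}\mbox{}
\begin{enumerate}
\item \textup{(Sauer \cite{Sau72}, Shelah \cite{She72})} Let $\mathcal F$ be a
nonempty family of subsets of an $m$-element set. There is a set $Y$ with
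$|\mathcal F|\le(m+1)^{|Y|}$ such that every subset of $Y$ has the form $Z\cap Y$,
$Z\in\mathcal F$.
\item \textup{(Furstenberg and Kesten \cite{FK60})} If $\mu$ is invariant and
ergodic, then $\frac1n\log L_n\to\chi(\mu)$ almost surely.
\item \textup{(Benoist and Quint \cite[Theorem 1.1]{BQ16})} Let $A_1,A_2,\ldots$
be independent matrices with the same finitely supported law on $GL_d(\bR)$, and
let $\chi$ be their top Lyapunov exponent. Suppose that the semigroup generated
by the support has unbounded image in $PGL_d(\bR)$ and preserves no finite union
of nonzero proper subspaces. Then $(\log\|A_1\cdots A_n\|-n\chi)/\sqrt n$
converges in law to a centered Gaussian variable of positive variance.
\end{enumerate}
\end{thm}

\section{Proof of Theorems \ref{t:random} and \ref{t:all}}

We start with the upper bound, which uses the weighted norms of
\cite{Bar98,BE14}.

\begin{lem}\label{l:upper}
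If $|g|\le l_n$, then $\sum_{|v|=n}|g_v|\le6\cdot2^n$. Moreover,
$\log\ga_\om(l_n)\le12\cdot2^n$.
\end{lem}

\begin{proof}
Put $\theta_0=1/2$ and $\theta_m=u_{m-1}(\om_m)$ for $m\ge1$. In $G_{\tau^m\om}$
give $a$ the weight $\theta_m$ and $x_j$ the weight $\ell_m(j)-\theta_m$. Let
$\|h\|_m$ be the least weight of a word representing $h$. Thus $\|g\|_0=|g|/2$.

Let $m\ge1$, $i=\om_m$ and $\{i,j,k\}=\{0,1,2\}$. By \eqref{e:rec}, the weights of
$x_j$, $x_k$, $x_i$ are respectively
$$u_{m-1}(k),\qquad u_{m-1}(j),\qquad u_{m-1}(j)+u_{m-1}(k)=2\ell_{m-1}(i).$$
They are positive and satisfy the triangle inequalities. Hence, for all $m\ge0$,
we have $\theta_m<l_m$, and $\|h\|_m$ is attained on a word in which $a$
alternates with letters of $V$. If $x_{j_1},\ldots,x_{j_s}$ are the $V$-letters of
such a word, it contains at least $s-1$ letters $a$, so
\begin{equation}\label{e:syll}
\ell_m(j_1)+\dots+\ell_m(j_s)\le\|h\|_m+\theta_m .
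\end{equation}

For every letter $j$, the two sections of $x_j\in G_{\tau^{m-1}\om}$ have total
weight $2\ell_{m-1}(j)$. The sections of $a$ are trivial. So \eqref{e:syll} gives
$\|h_0\|_m+\|h_1\|_m\le2\|h\|_{m-1}+2\theta_{m-1}$ for $h\in G_{\tau^{m-1}\om}$.
Iterating and using $\theta_m<l_m\le2^{m-n}l_n$, we get
$$2^{-n}\sum_{|v|=n}\|g_v\|_n\le\frac{|g|}2+\sum_{m<n}\theta_m\le\frac32\,l_n .$$
By \eqref{e:syll} again, $|h|\le2s+1\le2\|h\|_n/l_n+3$ for $h\in G_{\tau^n\om}$.
The first claim follows.

The element $g$ is determined by its action on level $n$, for which there are at
most $2^{2^n}$ choices, and by its sections at that level. List words for these
sections, end each with a separator, and pad with separators. This gives a string
of length $7\cdot2^n$ in five symbols. Finally, $\log2+7\log5<12$.
\end{proof}

The next lemma describes the cube independent elements of \cite{EZ20}. We include
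a proof for completeness.

\begin{lem}\label{l:cube}
Fix a letter $i$. There are elements $g_1,g_2,\ldots$ of $G_\om$ with the
following properties.
\begin{itemize}
\item[a)] $|g_m|\le L_m$, and $g_m$ preserves the first $m$ digits of every ray
and changes the next one.
\item[b)] If $\om_m\ne i$, then $Z_i(g_m)$ is empty. If $\om_m=i$, then
$Z_i(g_m)$ contains exactly one ray through each vertex of level $m$.
\item[c)] For any $m_1<\dots<m_p$ and any ray $\xi$, the $2^p$ rays
$g_{m_1}^{\eta_1}\cdots g_{m_p}^{\eta_p}\xi$, $\eta\in\{0,1\}^p$, are distinct.
\end{itemize}
\end{lem}

\begin{proof}
For a letter $t$ write $x=x_t$, and let $y,z$ be the other two nontrivial elements
of $V$. Define a substitution on words in the syllables $ax,ay,az$ by
$$\zeta_t:\quad ax\mapsto ay\,ax\,az,\qquad ay\mapsto ay\,ay,\qquad az\mapsto az\,az .$$
Put $\Delta(h)=(aha,h)$ and $s=a\cdot(a,a)$. The map $\Delta$ is a homomorphism,
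and $s$ is an involution that commutes with every $\Delta(h)$. If $t=\om_k$, then
in $G_{\tau^{k-1}\om}$ we have $x=(1,x)$, $y=(a,y)$, $z=(a,z)$. Therefore
$$ayay=\Delta(ay),\qquad azaz=\Delta(az),\qquad ayaxaz=a\cdot(axa,x)=s\Delta(ax).$$
So $\zeta_{\om_k}(w)=\Delta(w)$ whenever $w$ contains the syllable $ax_{\om_k}$ an
even number of times. Here $\zeta_{\om_k}(w)$ is evaluated in $G_{\tau^{k-1}\om}$
and $w$ in $G_{\tau^k\om}$.

Given $m$, let $j=i$ if $\om_m\ne i$, and let $j$ be any letter other than $i$ if
$\om_m=i$. In both cases $j\ne\om_m$. Put $w_m=ax_j$ and
$w_{k-1}=\zeta_{\om_k}(w_k)$ for $k=m,\ldots,1$. The word $w_m$ does not contain
$ax_{\om_m}$, and the words $w_k$, $k<m$, are squares. Hence
$w_{k-1}=(aw_ka,w_k)$ for all $k$. By downward induction, $w_k$ fixes level $m-k$
and all its sections at that level are $ax_j$ or $x_ja$; note that conjugation by
$a$ preserves this property.

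Let $g_m$ be the element represented by $w_0$. By \eqref{e:rec}, $w_0$ has
$\ell_m(j)$ syllables, and $2\ell_m(j)\le L_m$. This proves a). Each of the sets
$Z_i(ax_j)$, $Z_i(x_ja)$ is empty if $j=i$ and is a single ray otherwise, which
proves b).

For c), let $q$ be the first index at which $\eta$ and $\eta'$ differ, and cancel
the first $q-1$ factors. By a), the two resulting rays differ in digit $m_q+1$.
\end{proof}

For $s\ge1$ put
$$\rho(s)=\lceil2\log_2(s+24)\rceil .$$
Then $\rho(s)\le\rho(s+1)\le\rho(s)+1$ and $\sum_{s\ge1}2^{-\rho(s)}\le1/24$. All
our lower bounds come from the following proposition. On a first reading one may
take $k=0$ and $Y=\{o\}$, with $f_\varnothing=1$ and $f_Y=x_j$, $j\neq i$. That
case suffices for Theorem~\ref{t:sharp}.

\begin{prop}\label{p:main}
Fix a letter $i$, integers $0\le k<n$, and a finite set $Y$ of rays. Suppose that
for every $E\subset Y$ there is $f_E\in G_\om$ with
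$$Z_i(f_E)\cap Y=E,\qquad|Z_i(f_E)|\le2^k,\qquad|f_E|\le L_k .$$
For $k\le j<n$ let $D_j$ be such that $\om_{j+1}\ldots\om_{j+D_j}$ has at least
$2\rho(n-j)$ entries different from $i$. Then
$$\ka_n\ge\frac{|Y|}{6\cdot2^kK},\qquad\text{where}\quad
K=1+\sum_{j=k}^{n-1}3^{D_j}\,\frac{2^{n-j}L_j}{L_n}.$$
\end{prop}

\begin{proof}
Write $\phi=\phi_i$, $Z=Z_i$ and $\rho_j=\rho(n-j)$. The sequence $j+\rho_j$ is
nondecreasing, and $\sum_j2^{-\rho_j}\le1/24$.

\smallskip
\emph{Step 1: random spacers.} For $k\le j<n$ let $m_1<\dots<m_p$ be the list
consisting of all integers $m$ with $1\le m\le j-\rho_j$, followed by the first
$2\rho_j$ integers $m>j$ with $\om_m\ne i$. Then $p\ge j+\rho_j$ and
$m_p\le j+D_j$. A \emph{spacer of type $j$} is the random element
$$h=g_{m_1}^{\eta_1}\cdots g_{m_p}^{\eta_p},$$
where $\eta$ is uniform in $\{0,1\}^p$. For all rays $\xi,\xi'$ it satisfies
\begin{align}
|h|&\le2\cdot3^{D_j}L_j,\label{e:h1}\\
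|Z(h)|&\le2^{j-\rho_j+1},\label{e:h2}\\
\bP(h\xi=\xi')&\le2^{-j-\rho_j},\label{e:h3}\\
\bP(\xi\in Z(h))&\le2^{1-2\rho_j}.\label{e:h4}
\end{align}
The first three follow from parts a), b), c) of Lemma~\ref{l:cube} respectively,
using $\sum_{m\le m_p}L_m\le2L_{m_p}$ for \eqref{e:h1}.

To prove \eqref{e:h4}, suppose $\xi\in Z(h)$. The last $2\rho_j$ factors of $h$
have empty $Z$. So by \eqref{e:cocycle} there is $q\le p-2\rho_j$ such that the
ray $g_{m_{q+1}}^{\eta_{q+1}}\cdots g_{m_p}^{\eta_p}\xi$ lies in $Z(g_{m_q})$.
This ray has the same first $m_q$ digits as $\xi$, and $Z(g_{m_q})$ contains at
most one ray with those digits. By Lemma~\ref{l:cube}\,c), the probability of
this event is at most $2^{-(p-q)}$. Summing over $q$ gives \eqref{e:h4}.

\smallskip
\emph{Step 2: encoding.} Let $N=2^{n-k}$. Choose uniformly random subsets
$E_1,\ldots,E_N$ of $Y$ and put $f_t=f_{E_t}$. For $1\le t<N$ let $h_t$ be a
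spacer of type $k+v(t)$, where $2^{v(t)}$ is the largest power of $2$ dividing
$t$. All these choices are independent. Consider the element
$$W=f_Nh_{N-1}f_{N-1}\cdots h_2f_2h_1f_1 .$$
There are $2^{n-1-j}$ spacers of type $j$. By \eqref{e:h1},
$$|W|\le2^{n-k}L_k+\sum_{j=k}^{n-1}2^{n-j}3^{D_j}L_j\le KL_n .$$
Let $z_t$ be the bound \eqref{e:h2} for $|Z(h_t)|$. Then
\begin{equation}\label{e:z}
\sum_{t=1}^{N-1}z_t=\sum_{j=k}^{n-1}2^{n-\rho_j}\le\frac{2^n}{24}.
\end{equation}

\smallskip
\emph{Step 3: decoding.} Write $W=U_tf_tP_t$, where $P_t$ and $U_t$ are the
products of the factors to the right and to the left of $f_t$. For $y\in Y$
define the error bit $\delta_{t,y}=\phi(U_t,f_ty)$. By \eqref{e:cocycle},
$$\phi(f_t,y)=\phi(W,P_t^{-1}y)+\phi(P_t,P_t^{-1}y)+\delta_{t,y}.$$
The left side tells whether $y\in E_t$. The element $P_t$ depends only on the
spacers and on $E_1,\ldots,E_{t-1}$. So, by induction on $t$, the sets
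$E_1,\ldots,E_N$ are determined by $W$, the spacers, and the array
$\delta=(\delta_{t,y})$.

\smallskip
\emph{Step 4: errors are rare.} For $1\le d<N$ put $\beta(d)=2^{-j-\rho_j}$, where
$j=k+\lfloor\log_2d\rfloor$. Then
\begin{equation}\label{e:beta}
\sum_{d=1}^{N-1}\beta(d)=\sum_{j=k}^{n-1}2^{j-k}2^{-j-\rho_j}\le\frac{2^{-k}}{24}.
\end{equation}
Suppose that a product of consecutive factors of $W$ includes $d\ge1$ spacers.
One of them has type at least $k+\lfloor\log_2d\rfloor$. Conditioning on all the
other factors and applying \eqref{e:h3}, we see that the product sends a given
ray to another given ray with probability at most $\beta(d)$.

Fix $y\in Y$ and $t$. Put $\xi_t=f_ty$ and $\xi_{s+1}=f_{s+1}h_s\xi_s$ for
$t\le s<N$. If $\delta_{t,y}=1$, then by \eqref{e:cocycle} there is $s$ with
$t\le s<N$ such that $h_s\xi_s\in Z(f_{s+1})$ or $\xi_s\in Z(h_s)$. The ray
$h_s\xi_s$ is independent of $f_{s+1}$, and $\xi_s$ is independent of $h_s$. Hence
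\begin{align*}
\bP\bigl(h_s\xi_s\in Z(f_{s+1})\bigr)&\le2^k\beta(s-t+1)&&(s\ge t),\\
\bP\bigl(\xi_s\in Z(h_s)\bigr)&\le z_s\,\beta(s-t)&&(s>t),\\
\bP\bigl(\xi_t\in Z(h_t)\bigr)&\le2/24^2,
\end{align*}
where the last line uses \eqref{e:h4}. Sum over $s$ and $t$. By \eqref{e:z} and
\eqref{e:beta},
$$\sum_{t=1}^N\bP(\delta_{t,y}=1)\le\frac N{24}+\frac{2^n}{24}\cdot\frac{2^{-k}}{24}
+\frac{2N}{24^2}<\frac N{10}.$$

\smallskip
\emph{Step 5: counting.} Let $H$ denote Shannon entropy in bits. The binary
entropy function is concave, increases on $[0,1/2]$, and is less than $1/2$ at
$1/10$. So subadditivity and Step 4 give $H(\delta)\le N|Y|/2$. By Step 3,
$$N|Y|=H(E_1,\ldots,E_N\mid h_1,\ldots,h_{N-1})\le H(W)+H(\delta).$$
Thus $\log_2\ga_\om(KL_n)\ge H(W)\ge N|Y|/2$. Since $\lceil K\rceil\le2K$ and
$\frac14\log2>\frac16$, inequality \eqref{e:submult} yields
$\log\ga_\om(L_n)\ge N|Y|/(6K)$.
\end{proof}

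The proposition is weak when $\om$ has a long stretch made up almost entirely of
the letter $i$. A general sequence may have such stretches for each of the three
letters. The next lemma allows us to choose $i$ anew on each part of $\om$.

\begin{lem}\label{l:transfer}
Let $n\ge1$, $q=2\rho(n)$, $D\ge q$, and $0\le k\le k'\le n$. Suppose that, for two
different letters $i$, every subword of length $D$ of $\om_{k+1}\ldots\om_{k'}$
has at least $q$ entries different from $i$. Then $\ka_{k'}\ge24^{-D}\ka_k$.
\end{lem}

\begin{proof}
Let $n'=k'-D$. If $n'\le k+3$, then $\ka_{k'}\ge2^{-D-3}\ka_k$ and we are done.
Assume $n'>k+3$.

Let $\mathcal F_i=\{Z_i(g):|g|\le l_k\}$. By Lemma~\ref{l:germs}\,c), one of the
two given letters satisfies
$|\mathcal F_i|\ge(\ga_\om(l_k)/2)^{1/2}\ge\ga_\om(l_k)^{1/4}$; here we used
$\ga_\om(l_k)\ge5$. Fix this $i$. Since $l_k\le3^k$, Lemma~\ref{l:germs}\,b) shows
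that the members of $\mathcal F_i$ lie in a set of size $m\le2\cdot3^k+1$, so that
$\log(m+1)\le2n$. By Lemma~\ref{l:L}\,a) and \eqref{e:submult},
$\log\ga_\om(l_k)\ge2^k\ka_k/n$. Theorem~\ref{t:known}\,(1) now gives a set $Y$
with
$$|Y|\ge\frac{2^k\ka_k}{8n^2}$$
such that every $E\subset Y$ equals $Z_i(f_E)\cap Y$ for some $f_E$ of length at
most $l_k$. By Lemmas~\ref{l:germs}\,a) and~\ref{l:upper},
$|Z_i(f_E)|\le6\cdot2^k\le2^{k+3}$.

Apply Proposition~\ref{p:main} with $k+3$ and $n'$ in place of $k$ and $n$, and
with all $D_j=D$. By Lemma~\ref{l:L}\,a) we have $K\le n3^D$. Therefore
$$\ka_{k'}\ge2^{-D}\ka_{n'}\ge\frac{\ka_k}{384\,n^3\,6^D}.$$
It remains to note that $4^D\ge(n+24)^8\ge384\,n^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:all}]
For fixed $n$ the function $\ka_n$ is locally constant on $\Om$, so we may assume
$\om\notin\Om_0$. The upper bound follows from Lemma~\ref{l:upper},
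Lemma~\ref{l:L}\,a) and \eqref{e:submult}.

For the lower bound let $q=2\rho(n)$ and $B=\lfloor n/(2q)\rfloor$. Cut
$\om_1\ldots\om_{2qB}$ into $B$ blocks of length $2q$, and label each block by one
of its most frequent letters. A block whose label is not $i$ has at least $q$
entries different from $i$. A \emph{run} is a maximal string of consecutive
blocks with the same label. Let $R_s$ be the number of runs with at least $2^s$
blocks. Then $\sum_{s\ge0}2^sR_s\le2B\le n/q$. Hence we can fix $s\ge0$ such that
$$2^s\le\sqrt n\qquad\text{and}\qquad2^sR_s\le\frac{2n}{q\log_2n}.$$

Call a run \emph{long} if it has at least $2^s$ blocks, and put $D=2^{s+2}q$.
Cutting $\om_1\ldots\om_{2qB}$ at the beginning of each long run, we obtain at
most $R_s+1$ segments, each containing at most one long run. For each segment
there are thus two letters $i$ that do not label a long run in it. A subword of
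length $D$ of the segment contains $2^s$ consecutive blocks, and these cannot all
be labeled by such a letter $i$. So Lemma~\ref{l:transfer} applies to every
segment, and
$$\ka_n\ge2^{-2q}\,24^{-(R_s+1)D}\ka_0 .$$
Since $(R_s+1)D\le8n/\log_2n+4q\sqrt n$ and $q=O(\log n)$, the lower bound
follows.

If $L_n\le r<L_{n+1}$, then $\log r=\log L_n+O(1)$ and
$\log\log\ga_\om(r)=n\log2+O(n/\log n)$. This proves the statement about upper
and lower limits. The last statement follows from Lemma~\ref{l:L}\,c).
\end{proof}

To obtain the numerical part of Theorem~\ref{t:random} we estimate the Lyapunov
exponent.

\begin{lem}\label{l:chi}
For the uniform Bernoulli measure, $0.8417<\chi\le\log(7/3)$.
\end{lem}

\begin{proof}
Consider the probability vector $p^{(n)}=u_n/L_n$. It is independent of
$\om_{n+1}$, so \eqref{e:rec} gives
\begin{equation}\label{e:incr}
\bE\log\frac{L_{n+1}}{L_n}=\frac13\,\bE\sum_i\log\bigl(2+p^{(n)}_i\bigr).
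\end{equation}
By concavity this is at most $\log(7/3)$.

For a probability vector $p$ let
$Q(p)=\sum_i(p_i-\frac13)^2=\frac13\sum_{i<j}(p_i-p_j)^2$. If $p^{(n)}=p$ and
$\om_{n+1}=i$, then the coordinates of $p^{(n+1)}$ are $p_i$, $p_i+2p_j$,
$p_i+2p_k$ divided by $2+p_i$, where $\{i,j,k\}=\{0,1,2\}$. Since
$p_j^2+p_k^2+(p_j-p_k)^2=3Q(p)+2p_i-4p_i^2$, we get
$$\bE\bigl(Q(p^{(n+1)})\mid p^{(n)}=p\bigr)=\frac49\sum_i\frac{3Q(p)+2p_i-4p_i^2}{(2+p_i)^2}.$$
By convexity, $\sum_i(2+p_i)^{-2}\le\frac19+\frac14+\frac14=\frac{11}{18}$. Next,
$$\frac{2t-4t^2}{(2+t)^2}=\frac2{49}-\frac{54}{343}\Bigl(t-\frac13\Bigr)
-\frac{1152-54t}{343(2+t)^2}\Bigl(t-\frac13\Bigr)^2,$$
and $\frac{1152-54t}{343(2+t)^2}\ge\frac{122}{343}>\frac13$ on $[0,1]$. So the
conditional expectation is at most
$$\frac{22}{27}Q(p)+\frac49\Bigl(\frac6{49}-\frac{Q(p)}3\Bigr)=\frac23Q(p)+\frac8{147}.$$
As $Q(p^{(0)})=0$, induction gives $\bE\,Q(p^{(n)})\le8/49$ for all $n$.

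The function $\log(2+t)$ has positive third derivative. Hence the quotient
$\bigl(\log(2+t)-\log\frac73-\frac37(t-\frac13)\bigr)/(t-\frac13)^2$ increases
with $t$. Its value at $t=0$ is $9(\frac17-\log\frac76)>-0.102$. Therefore
\eqref{e:incr} is at least $\log\frac73-\frac{0.102}3\cdot\frac8{49}>0.8417$.
Averaging over $n$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:random}]
The formula for the limit follows from Theorems~\ref{t:all}
and~\ref{t:known}\,(2). Lemma~\ref{l:L} gives $\log2\le\chi(\mu)\le\log\lambda$.

If $\mu(\Om_\infty)=1$, then some complete word has positive probability, so it
almost surely occurs with positive frequency. The number of disjoint complete
subwords of $\om_1\ldots\om_n$ then grows linearly, and $\chi(\mu)>\log2$ by
Lemma~\ref{l:L}\,b). Otherwise $\mu(\Om_\infty)=0$ by ergodicity. If a letter $j$
occurs in $\om$ finitely often, then $\ell_n(j)=O(2^n)$ by \eqref{e:rec}, and
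$L_n=O(n2^n)$ by Lemma~\ref{l:L}\,a). So in this case $\chi(\mu)=\log2$.

Part b) follows from Lemma~\ref{l:chi}, because $\log2/\log(7/3)>0.818$ and
$\log2/0.8417<0.824$.
\end{proof}

\section{Proof of Theorem \ref{t:sharp}}

Let $\om\in\Om_\infty$. For $1\le s\le n$ let $T_{n,s}$ be the maximal number of
disjoint complete subwords of $\om_{n-s+1}\ldots\om_n$. Let $D_{n,s}$ be the least
$D$ such that $\om_{n-s+1}\ldots\om_{n-s+D}$ has $2\rho(s)$ nonzero entries. Let
$S_n$ be the least $s$ with $T_{n,s}\ge1$, or $n+1$ if there is none.

\begin{lem}\label{l:two}
For all $n$,
$$\frac16\Bigl(1+\sum_{s=1}^n3^{D_{n,s}}(6/7)^{T_{n,s}}\Bigr)^{-1}\le\ka_n\le12\cdot3^{S_n}.$$
\end{lem}

\begin{proof}
The case $n=0$ is clear. For the lower bound apply Proposition~\ref{p:main} with
$i=0$, $k=0$, $Y=\{o\}$, $f_\varnothing=1$ and $f_Y=x_1$. By Lemma~\ref{l:L} we
have $2^sL_{n-s}/L_n\le(6/7)^{T_{n,s}}$.

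For the upper bound, note that $L_n\le3^{S_n}l_n$. This follows from
Lemma~\ref{l:L}\,a), b) if $S_n\le n$, and from $L_n\le3^{n+1}$ otherwise. Now use
Lemma~\ref{l:upper} and \eqref{e:submult}.
\end{proof}

\textbf{Part a)} Here $S_n\le T$, $T_{n,s}\ge\lfloor s/T\rfloor$ and
$D_{n,s}\le T\rho(s)$. The series
$$\sum_{s\ge1}3^{T\rho(s)}(6/7)^{\lfloor s/T\rfloor}$$
converges, because $3^{T\rho(s)}$ grows polynomially in $s$. So Lemma~\ref{l:two}
bounds $\ka_n$ above and below by positive constants depending only on $T$.

\smallskip
\textbf{Part b)} Each $M_i$ dominates the identity matrix entrywise, and its
column with index $i$ is positive. So the product over a complete period has
positive entries. By the Perron--Frobenius theorem and Lemma~\ref{l:L}\,a), the
ratio $L_n/\Lambda^{n/q}$ stays between two positive constants. The same then
holds for $L_n^\al/2^n$. Since $L_{n+1}\le3L_n$, part a) gives
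$$c\,r^\al\le\log\ga_\om(r)\le C\,r^\al\qquad(r\ge1)$$
with $c,C>0$. For $\om=(012)^\infty$ we have $\al=\al_0$ by Lemma~\ref{l:L}\,c).

\smallskip
\textbf{Part c)} Extend $\mu$ to an ergodic invariant measure on two-sided
sequences. The definitions of $T_{n,s}$ and $D_{n,s}$ then make sense for all
$s\ge1$. Put
$$K_n^*=1+\sum_{s\ge1}3^{D_{n,s}}(6/7)^{T_{n,s}},\qquad S_n^*=\min\{s:T_{n,s}\ge1\}.$$
The laws of these variables do not depend on $n$, and Lemma~\ref{l:two} gives
$1/(6K_n^*)\le\ka_n\le12\cdot3^{S_n^*}$. It suffices to show that $K_0^*$ and
$S_0^*$ are almost surely finite.

Apply the ergodic theorem to the inverse shift. Some complete word has positive
frequency, so $\liminf T_{0,s}/s>0$. For every $0<\eta<1$, the number of nonzero
entries with indices in $(-s,-s+\eta s]$ is asymptotic to $\eta s\,\mu(\om_1\ne0)$,
which eventually exceeds $2\rho(s)$. So $D_{0,s}=o(s)$. Each $D_{0,s}$ is finite
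because $\mu(\Om_\infty)=1$. Hence $S_0^*$ is finite and the series defining
$K_0^*$ converges. \qed

\section{Proof of Theorem \ref{t:clt}}

Here $\mu$ is the uniform Bernoulli measure and $\chi=\chi(\mu)$.

\begin{lem}\label{l:clt}
The variables $(\log L_n-n\chi)/\sqrt n$ converge in law to a centered Gaussian
variable of variance $\sigma^2>0$.
\end{lem}

\begin{proof}
All matrix norms are equivalent, so it suffices to check the hypotheses of
Theorem~\ref{t:known}\,(3). Each $M_i$ is diagonalizable with eigenvalues
$1,2,2$. Hence its powers are unbounded in $PGL_3(\bR)$, and $M_i$ is a polynomial
in $M_i^m$ for every $m\ge1$.

Suppose a finite union of nonzero proper subspaces is invariant, and let $U$ be
one of them of maximal dimension. Then $U$ is invariant under a power of each
$M_i$, hence under each $M_i$. We have $(M_i-2I)v=v_iw_i$, where $w_i$ has
coordinate $-1$ in position $i$ and $1$ elsewhere. So $U$ contains some $w_i$. As
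$w_i$ has no zero coordinate, $U$ contains $w_0,w_1,w_2$. These span $\bR^3$, a
contradiction.
\end{proof}

\textbf{Part a)} Let $q=2\rho(n)\ge4\log n$. By Hoeffding's inequality, a random
word of length $6q$ has fewer than $q$ entries different from a given letter with
probability at most $e^{-3q}\le n^{-12}$. By a union bound and the Borel--Cantelli
lemma, almost surely Lemma~\ref{l:transfer} applies for all large $n$ with $k=0$,
$k'=n$ and $D=6q$. Thus $24^{-12\rho(n)}\le\ka_n\le12(n+3)$ for all large $n$.

\smallskip
\textbf{Part b)} For $r\ge3$ put
$$\nu_\om(r)=\max\{n:L_n(\om)\le r\},\qquad
X_r'(\om)=\frac{\nu_\om(r)-\chi^{-1}\log r}{\sqrt{\log r}}.$$
By part a), $X_r-X_r'\log2\to0$ almost surely. Fix $x\in\bR$ and let
$n=\lceil\chi^{-1}\log r+x\sqrt{\log r}\,\rceil$. The inequality $X_r'\ge x$ is
equivalent to $\log L_n\le\log r$, and $(\log r-n\chi)/\sqrt n\to-x\chi^{3/2}$ as
$r\to\infty$. By Lemma~\ref{l:clt}, $X_r'$ converges in law to a centered Gaussian
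variable of variance $\sigma^2/\chi^3$.

\smallskip
\textbf{Part c)} By part b), for every $A$,
$$\mu\bigl(\limsup_r X_r'\ge A\bigr)\ge\lim_r\mu(X_r'>A)>0 .$$
The column sums of $M_{\om_1}$ are $2$ or $3$, so
$2L_n(\tau\om)\le L_{n+1}(\om)\le3L_n(\tau\om)$. Hence $\nu_\om-\nu_{\tau\om}$ is
bounded, and $\limsup X_r'$ is shift-invariant. By ergodicity it equals $+\infty$
almost surely. In the same way $\liminf X_r'=-\infty$.

The measure $\mu\times\mu$ is ergodic for $\tau\times\tau$, and
$X_r'(\om)-X_r'(\om')$ also has a nondegenerate Gaussian limit. The same argument
shows that $X_r(\om)-X_r(\om')$ is almost surely unbounded in both directions. But
$\ga_\om\preceq\ga_{\om'}$ implies $\log\ga_\om\le C\log\ga_{\om'}$ by
\eqref{e:submult}, and hence $\limsup\,(X_r(\om)-X_r(\om'))\le0$. So almost surely
this relation fails, and by symmetry so does the opposite one. \qed

\section{Concluding Remarks}

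The upper bound in \cite[Theorem 1]{BGV14} also covers the $p$-groups of
\cite{Gri85} for odd primes $p$. Our results concern $p=2$ only. They rest on the
fact that the same numbers $\ell_n(j)$ govern the contraction in
Lemma~\ref{l:upper} and the lengths in Lemma~\ref{l:cube}. We do not know a
matching pair of statements for odd $p$.

We have no reason to think that the error term $n/\log n$ in Theorem~\ref{t:all}
is optimal. For example, for $\om=(01)^\infty$ the estimates of \cite{Ers04} are
much finer. It is natural to ask whether $\ka_n(\om)\ge n^{-C}$ for all $\om$ and
$n\ge2$.

For Bernoulli sequences, Theorem~\ref{t:sharp}\,c) shows that $\log\ka_n$ is
bounded in probability, and Theorem~\ref{t:clt}\,a) shows that it is almost surely
$O(\log n)$. To find the growth of a random group up to equivalence at all radii,
one would have to understand the rare values of $n$ near which $\om$ omits a
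letter for a long time. We leave this open.

\end{document}
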